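# How many facets does a convex body need? The $n^{n/4}$ threshold for volume approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex body in $\mathbb R^n$ can be approximated by a polytope with $N$ facets with relative symmetric-difference error at most $C\sqrt n\,N^{-2/(n-1)}$. For every $N$ this is optimal up to a power of $\log n$. For each fixed error $\varepsilon\in(0,1)$, the number of facets needed in the worst case is $n^{(1/4+o(1))n}$. The previous bounds were $e^{cn}$ and $n^{(1/2+o(1))n}$. In particular, Kur's conjecture that the Euclidean ball is the hardest body to approximate is false.

## 1. Introduction

For a convex body $K\subset\mathbb R^n$, $n\ge2$, and $N\ge n+1$, let
$$e(K,N)=\inf_P\frac{|K\triangle P|}{|K|},$$
where $P$ ranges over all polytopes with at most $N$ facets, in arbitrary position. Put
$$e_n(N)=\sup_K e(K,N),\qquad N_n(\varepsilon)=\min\{N:e_n(N)\le\varepsilon\}.$$
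The letters $c,C$ denote positive absolute constants.

### Previous results

For the Euclidean ball $B^n$ and $N\ge10^n$, the error $e(B^n,N)$ has order $N^{-2/(n-1)}$. The lower bound is due to Ludwig, Schütt and Werner [LSW], and the upper bound to Kur [Ku]. Thus exponentially many facets suffice for the ball.

Kur [Ku, §2.2] conjectured that $e(K,N)\le e(B^n,N)$ for all $K$ and $N$, in analogy with Macbeath's theorem on inscribed polytopes [Ma]. As he noted, exponentially many facets would then suffice for every convex body. For a fixed smooth body, the conjecture holds asymptotically as $N\to\infty$, by Ludwig's formula [Lu].

Recently Gorodzha, Hoehner and Kur [GHK] determined the rate of approximation of the ball with a given number of *vertices*. They also disproved the vertex analogue of the conjecture, using the cube.

For facets and general bodies, the best bounds I know are
$$cN^{-2/(n-1)}\le e_n(N)\le Cn\,N^{-2/(n-1)},\qquad e^{c(\varepsilon)n}\le N_n(\varepsilon)\le n^{(1/2+o(1))n}.$$
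The lower bounds come from the ball. The upper bounds come from approximations $K\subset P\subset(1+\eta)K$ with $C^n\eta^{-(n-1)/2}$ facets; see Naszódi, Nazarov and Ryabogin [NNR] and Arya, da Fonseca and Mount [AFM].

### New results

**Theorem 1.** For every $n\ge2$, every convex body $K\subset\mathbb R^n$ and every $N\ge n+1$,
$$e(K,N)\le C\sqrt n\,N^{-2/(n-1)}.$$

**Theorem 2.** There are convex bodies $K_n\subset\mathbb R^n$ such that, for every fixed $\varepsilon\in(0,1)$, every polytope $P$ with $|K_n\triangle P|\le\varepsilon|K_n|$ has at least $n^{(1/4-o(1))n}$ facets. Consequently
$$N_n(\varepsilon)=n^{(1/4+o(1))n}.$$

Thus $e_n(\lceil n^{an}\rceil)$ tends to $1$ if $0<a<1/4$, and to $0$ if $a>1/4$.

**Theorem 3.** For all sufficiently large $n$ and all $N\ge n+1$,
$$e_n(N)\ge \frac{c}{(\log n)^{27}}\min\{1,\sqrt n\,N^{-2/(n-1)}\}.$$

Together with Kur's bound for the ball, Theorems 2 and 3 show that his conjecture fails for all large $n$ and all $N\ge C^n$. I have not optimized the exponent $27$, and I do not know whether a logarithm is needed.

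### Methods

For Theorem 1, we deform $K$ into the unit ball of an $\ell_p$-sum of positive parts of linear functionals. The deformation is a volume-preserving flow in $p$. Its speed is controlled by concentration of information, an idea of Bobkov and Madiman [BM1]. We then sample the functionals, in the spirit of Kur's random half-spaces and of sensitivity sampling [LS].

The hard bodies are built from products of hexagonal tilings. We show that a good approximant must reproduce most of the hexagonal creases. The rigidity behind this is a quantitative relative of the indecomposability of simplicial polytopes [Sh].

### Standard facts

* **(F1)** (Prékopa–Leindler; see [AGM].) Marginals of log-concave functions are log-concave. A measure $\nu$ with log-concave density satisfies $\nu((1-t)A+tB)\ge\nu(A)^{1-t}\nu(B)^t$ for $0<t<1$.
* **(F2)** (Borell [Bo].) If $f$ is log-concave and integrable on $(0,\infty)$, then $t\mapsto\Gamma(t+1)^{-1}\int_0^\infty r^tf(r)\,dr$ is log-concave for $t>0$.
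* **(F3)** A log-concave probability density $p$ on $\mathbb R^k$ has entropy at most $k-\log\|p\|_\infty$ [BM2]. If $k=1$, its standard deviation is at most $1/\|p\|_\infty$ [LV].
* **(F4)** If $K$ has centroid $0$, every half-space bounded by a hyperplane through $0$ contains volume at least $|K|/e$ of $K$ (Grünbaum; see [AGM]). Also $|K\cap-K|\ge2^{-n}|K|$ [MP].
* **(F5)** (V. Milman; see [AGM].) After a linear change of variables, an origin-symmetric convex body and its polar can each be covered by $C^n$ unit balls.
* **(F6)** (Weak type of the Beurling transform; see [AIM].) If $b:\mathbb C\to\mathbb C$ is Lipschitz and compactly supported, then $|\{|\partial b|>s\}|\le C\|\bar\partial b\|_1/s$ for $s>0$.

## 2. The upper bound

If $L,L'$ contain $0$ in their interiors and have gauges $G,G'$, polar integration gives
$$|L\triangle L'|=\frac1n\int_{S^{n-1}}|G^{-n}-G'^{-n}|=\int_L\big|1-(G/G')^n\big|.\tag{1}$$

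**Lemma 4.** Let $L$ have gauge $G$, let $a\ne0$ and $s>0$, and put $q=(\langle a,\cdot\rangle_+/G)^s$. Let $X$ have density proportional to $q1_L$, and let $Z=\log q(X)-\mathbb E\log q(X)$. Then
$$\mathbb EZ^2\le n-1,\qquad \mathbb E e^{|Z|/(2\sqrt n)}\le4.$$

*Proof.* Put $I(t)=\int_L(\langle a,x\rangle_+/G(x))^t\,dx$. In polar coordinates,
$$n\,\Gamma(n+t)\,I(t)=\int_{\mathbb R^n}\langle a,x\rangle_+^t\,e^{-G(x)}\,dx.$$
By (F1) and (F2), $(t+1)\cdots(t+n-1)I(t)$ is log-concave. Hence $J=\log I$ satisfies $J''(t)\le(n-1)/t^2$, and $\mathbb EZ^2=s^2J''(s)\le n-1$.

For $|\lambda|\le1/2$, Taylor's formula gives
$$\log\mathbb Ee^{\lambda Z}=J(s+\lambda s)-J(s)-\lambda sJ'(s)\le2n\lambda^2.$$
Take $\lambda=\pm1/(2\sqrt n)$. ∎

**Proposition 5.** Let $K$ be a convex body with $0$ in its interior, and let $p>1$. There are finitely many nonzero vectors $a_j$ such that
$$L=\Big\{x:\sum_j\langle a_j,x\rangle_+^p\le1\Big\}$$
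is a convex body and $|K\triangle L|\le n^{3/2}|K|/p$.

*Proof.* Approximate $K$ by a polytope $\{x:\langle b_j,x\rangle\le1\ \forall j\}$. For $s\ge p$ and real weights $w=(w_j)$, define
$$G(x)=\Big(\sum_j\big(e^{w_j}\langle b_j,x\rangle_+\big)^s\Big)^{1/s},\qquad L(s,w)=\{G\le1\},$$
$$q_j=\Big(\frac{e^{w_j}\langle b_j,\cdot\rangle_+}{G}\Big)^s,\qquad m_j(s,w)=\frac{\int_{L(s,w)}q_j\log q_j}{\int_{L(s,w)}q_j}.$$
The functions $q_j$ are $0$-homogeneous and sum to $1$. By choosing the polytope and then a large $p_0>p$, we make $|K\triangle L(p_0,0)|$ as small as we wish.

Solve, backwards from $s=p_0$, the system
$$w_j'(s)=-m_j(s,w(s))/s^2,\qquad w(p_0)=0.$$
Its right side is continuous. If $\bar q_j$ is the mean of $q_j$ on $L(s,w)$, Jensen's inequality gives $\log\bar q_j\le m_j\le0$. For $s\in[p,p_0]$, the definitions give $\bar q_j\ge e^{-A(1+\|w\|_\infty)}$, with $A$ depending only on $n,p_0$ and the $b_j$. So the right side grows at most linearly in $w$, and a solution exists on all of $[p,p_0]$.

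Write $L_s=L(s,w(s))$. Along the solution,
$$\frac{d}{ds}\log G=\sum_jq_jw_j'+\frac1{s^2}\sum_jq_j\log q_j=\frac1{s^2}\sum_jq_j(\log q_j-m_j).$$
This has integral zero over $L_s$. Since $\frac d{ds}|L_s|=-n\int_{L_s}\frac d{ds}\log G$, the volume is constant. By (1), and Lemma 4 applied to each $q_j$,
$$|L_p\triangle L_{p_0}|\le\int_p^{p_0}\frac n{s^2}\sum_j\int_{L_s}q_j|\log q_j-m_j|\,dx\,ds\le\frac{n\sqrt{n-1}}p\,|L_{p_0}|.$$
Since $\sqrt{n-1}<\sqrt n$, the body $L=L_p$ works when the initial approximation is close enough. ∎

The next lemma is the Bronshtein–Ivanov net argument ([BI]; see also [NNR]), carried out in the position given by (F5).

**Lemma 6.** Suppose that every half-space bounded by a hyperplane through $0$ contains at least a quarter of the volume of the convex body $L$. For $0<\eta<1$ there are sets $\mathcal X\subset L$ and $\mathcal Y\subset L^\circ$, each of size at most $C^n\eta^{-(n-1)/2}$, such that
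$$\max_{x\in\mathcal X}\langle x,\cdot\rangle\ge(1-\eta)h_L,\qquad \max_{y\in\mathcal Y}\langle y,\cdot\rangle\ge(1-\eta)G.$$
Here $h_L$ and $G$ are the support function and the gauge of $L$.

*Proof.* Let $X$ be uniform in $L$, and let $z=\mathbb EX$. For $a\neq0$, the variable $\langle a,X\rangle$ lies in $[0,h_L(a)]$ with probability at least $1/4$. By (F3), its standard deviation is at most $4h_L(a)$. Chebyshev's inequality then gives $-\langle a,z\rangle\le8h_L(a)$. Thus $-z/8\in L$, and so $L\supset(L-z)/9$.

By (F4), $L_0=L\cap-L$ has volume at least $18^{-n}|L|$. A maximal packing by translates of $L_0/2$ with centers in $L$ shows that $C^n$ translates of $L_0$ cover $L$. Also $L^\circ\subset L_0^\circ$. By (F5), we may assume that $L$ and $L^\circ$ are each covered by $C^n$ unit balls.

Consider pairs $(x,y)\in L\times L^\circ$ with $\langle x,y\rangle=1$. Call two such pairs separated if
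$$(1-\langle x',y\rangle)+(1-\langle x,y'\rangle)>\eta.$$
Both summands are nonnegative. For separated pairs and $t,t'\ge1$,
$$|x+ty-x'-t'y'|^2\ge4\langle x-x',ty-t'y'\rangle>4\eta.$$
So, in a separated family, the unit segments starting at $x+y$ in direction $y$ have disjoint $\sqrt\eta$-neighborhoods. Each neighborhood has volume at least $|B^{n-1}|\eta^{(n-1)/2}$. All lie in $L+L^\circ+2B^n$, which has volume at most $C^n|B^n|$.

Hence a separated family has at most $C^n\eta^{-(n-1)/2}$ members. Every boundary point of $L$ or of $L^\circ$ belongs to some pair. The two components of a maximal separated family therefore give $\mathcal X$ and $\mathcal Y$. ∎

**Proof of Theorem 1.** Put the centroid of $K$ at $0$. Let $p\ge20n^{3/2}$, and take $L$ from Proposition 5. Then $|K\triangle L|\le|K|/20$, so by (F4) Lemma 6 applies to $L$. Use it with $\eta=n/p$, noting that $(1-\eta)^p\ge e^{-2n}$.

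Let $G$ be the gauge of $L$, and put
$$q_j=(\langle a_j,\cdot\rangle_+/G)^p,\qquad m_j=\frac{\int_Lq_j\log q_j}{\int_Lq_j},\qquad Z_j=\log q_j-m_j.$$
Since $\max q_j=h_L(a_j)^p$,
$$\sum_je^{m_j}\le\sum_jh_L(a_j)^p\le e^{2n}\sum_{x\in\mathcal X}\sum_j\langle a_j,x\rangle_+^p\le e^{2n}\#\mathcal X.\tag{2}$$

For each $j$ and each $k\in\{0,\dots,2n\}$, independently select the vector $e^{-(m_j+2k)/p}a_j$ with probability $\min\{1,e^{m_j+k}\}$. Let $P$ be defined by the inequalities $\langle y,x\rangle\le1$, where $y$ runs over the selected vectors and over $\mathcal Y$. By (2), the expected number of inequalities is at most $C^n(p/n)^{(n-1)/2}$.

Let $G_P$ be the gauge of $P$, and put $Y=p\log(G_P/G)$. The vectors in $\mathcal Y$ ensure that $Y\ge-2n$. For each $x\ne0$,
$$\mathbb Ee^{Y(x)}\le1+\sum_{j,k}e^{m_j+k}\,q_j(x)\,e^{-m_j-2k}\le3.\tag{3}$$

To bound the lower tail of $Y$, fix an integer $1\le t\le n$. By Lemma 4 and Markov's inequality, all but a fraction $8e^{-t/(2\sqrt n)}$ of the points $x\in L$ satisfy
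$$\sum_{j:\,|Z_j(x)|\le t}q_j(x)\ge\tfrac12.$$
For such $x$, the sum of $e^{m_j+2t}=q_j(x)e^{2t-Z_j(x)}$ over these indices is at least $e^t/2$. So, with probability at least $1-\exp(-e^t/2)$, one of them is selected with $k=2t$. In that case $Y(x)\ge-5t$.

Let $X$ be uniform in $L$ and independent of $P$. The last paragraph and the bound $Y\ge-2n$ give
$$\mathbb P(Y(X)<-s)\le Ce^{-s/(10\sqrt n)}\qquad(s\ge0).$$
Using (1), (3) and $n/p\le1/(20\sqrt n)$, we obtain
$$\frac{\mathbb E|L\triangle P|}{|L|}=\mathbb E\big|1-e^{-nY(X)/p}\big|\le\frac{3n}p+\frac{Cn}p\int_0^\infty e^{ns/p-s/(10\sqrt n)}\,ds\le\frac{Cn^{3/2}}p.$$

By Markov's inequality, some realization has at most $(C_1p/n)^{(n-1)/2}$ facets and satisfies $|K\triangle P|\le Cn^{3/2}|K|/p$. Given $N$, choose $p=nN^{2/(n-1)}/C_1$. If this is less than $20n^{3/2}$, the theorem follows from $e(K,N)\le1$. ∎

## 3. The hard bodies

From now on $n$ is large, $d=n-1$, $m=\lfloor d/2\rfloor$ and $0<\delta\le1$.

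Let $\Lambda\subset\mathbb R^2$ be the triangular lattice with minimal distance $\delta$. Its Voronoi cells $H_v$, $v\in\Lambda$, are regular hexagons. We call their edges *walls*. Put $Q(y)=|y|^2/2$ and
$$\psi(y)=\max_{v\in\Lambda}\big(\langle v,y\rangle-Q(v)\big)=Q(y)-\tfrac12\operatorname{dist}(y,\Lambda)^2.$$
This function is convex, and affine with slope $v$ on $H_v$. Moreover $0\le Q-\psi\le\delta^2/6$ and $|\nabla Q-\nabla\psi|\le\delta$.

Split $x\in\mathbb R^d$ into blocks $x_1,\dots,x_m\in\mathbb R^2$ and, if $d$ is odd, one more coordinate $x_*$. Define
$$\Phi(x)=\sum_{i=1}^m\psi(x_i)+\frac{x_*^2}2,\qquad K_\delta=\Big\{t(x,1):x\in\mathbb R^d,\ 0\le t\le\frac1{n+\Phi(x)}\Big\}.$$
The term $x_*^2/2$ is omitted when $d$ is even. The set $K_\delta$ is a convex body, because $t(n+\Phi(z/t))$ is convex in $(z,t)$ and $\Phi$ grows quadratically.

Let $\rho_\beta$ be the product probability measure on $\mathbb R^d$ with density proportional to $e^{-\beta\Phi}$. The identity
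$$\Gamma(n)\,(n+\Phi)^{-n}=\int_0^\infty\beta^{n-1}e^{-\beta(n+\Phi)}\,d\beta$$
shows that the probability measure $\mu$ with density proportional to $(n+\Phi)^{-n}$ is a mixture of the $\rho_\beta$. Up to a constant factor, the mixing density lies between $\beta^{d/2}e^{-\beta n}$ and $\beta^{d/2}e^{-11\beta n/12}$. Hence there are absolute constants $0<\beta_0<\beta_1$ such that $\beta\in[\beta_0,\beta_1]$ with probability at least $1-e^{-n}$.

For such $\beta$, the density $w$ of one block is within absolute constant factors of $e^{-\beta|y|^2/2}$. We can therefore fix a ball $\Omega=\{|x|\le C\sqrt n\}$ with $\rho_\beta(\Omega)\ge1-e^{-n}$ for all these $\beta$.

**Lemma 7.** Suppose $P$ has at most $N$ facets and $|K_\delta\triangle P|\le\varepsilon|K_\delta|$. Then there are $\beta\in[\beta_0,\beta_1]$, a maximum $F$ of at most $N$ affine functions, and a function $\tau:\mathbb R^d\to[0,1]$ such that $\int\tau\,d\rho_\beta\le\varepsilon/(1-e^{-n})$ and, with $u=F-\Phi$,
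$$\tau\ge c\min\{1,|u|\},\qquad |u|\le\frac C{1-\tau}\qquad\text{on }\Omega.$$

*Proof.* On the ray $\{t(x,1):t>0\}$, each facet inequality reads $t\ell(x)\le\gamma$ with $\ell$ affine. An inequality with $\gamma\le0$, once satisfied, stays satisfied as $t$ increases. Normalize the other inequalities to have $\gamma=1$, and let $n+F$ be the maximum of their functions $\ell$. If $P$ meets the ray, it does so in an interval with upper endpoint $1/(n+F(x))$.

The volume element is $t^{n-1}dt\,dx$. So the relative error on this ray is at least
$$\tau(x)=\min\Big\{1,\Big|1-\Big(1+\frac{u(x)}{n+\Phi(x)}\Big)^{-n}\Big|\Big\},$$
where we set $\tau(x)=1$ if $n+F(x)\le0$. Thus $\int\tau\,d\mu\le\varepsilon$, and averaging gives a suitable $\beta$. The two pointwise bounds follow from $n\le n+\Phi\le Cn$ on $\Omega$. ∎

We write $\rho=\rho_\beta$ and $u=F-\Phi$ throughout. A *cell* of $F$ is the convex set on which one of its affine pieces attains the maximum. The next lemma lets us delete very steep pieces.

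**Lemma 8.** Let $M\ge1$ and let $k\geq1$ be an integer. Call a piece of $F$ steep if its slope has norm at least $C_2kM\sqrt n$, where $C_2$ is a large absolute constant. Let $U$ be the set of $x\in\Omega$ at which $|u(x)|\le M$ and the maximizing piece is unique and steep. Then $\rho(U)\le C\rho(u>M)/k$.

*Proof.* For $x\in U$ with $a=\nabla F(x)$, and $1\le t\le k$, put $r_t=t/(k\sqrt n)$ and $T_tx=x+r_ta/|a|$. For all $z$,
$$F(z)\ge F(x)+\langle a,z-x\rangle\ge F(x)+|a|\,(r_t-|z-T_tx|).$$
The point $x$ is the unique minimizer of $F$ on the ball of radius $r_t$ about $T_tx$. So $T_t$ is injective.

The function $\Phi$ is $C\sqrt n$-Lipschitz on $2\Omega$. Hence $|z-T_tx|\le r_{t-1}$ implies $u(z)\ge-M+C_2M-C>M$. Apply this first with $z=T_tx$, and then with a possible preimage $z\in U$ of $T_tx$ under $T_{t'}$, $t'<t$. It follows that the sets $T_t(U)$ are disjoint subsets of $\{u>M\}$.

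Each $T_t$ is a piecewise translation that changes the density of $\rho$ by a bounded factor. So $\rho(T_tU)\ge c\rho(U)$, and the lemma follows. ∎

## 4. Three lemmas

### 4.1 A test for curvature away from the walls

A *fiber* is obtained by choosing a block $i$ and fixing all other coordinates. On a fiber, $u=f-\psi$, where $f$ is a convex piecewise affine function of $y=x_i$. Its Laplacian $\Delta f$ is a nonnegative measure.

We write $\operatorname{Av}$ for the average over fibers, with $i$ uniform and the other coordinates distributed according to $\rho$. Integrals and gradients inside $\operatorname{Av}$ are taken in $y$.

On each hexagon, let $\chi$ be the product of the cubes of the distances to its six side lines, divided by $\delta^{18}$. Then $\chi$ is $C^2$ on $\mathbb R^2$ and vanishes on the walls. It satisfies
$$c\big(\operatorname{dist}(y,\text{walls})/\delta\big)^6\le\chi(y)\le1,\qquad|\nabla\chi|\le C/\delta,\qquad|\Delta\chi|\le C/\delta^2.$$

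**Lemma 9.** Let $\zeta\in C_c^\infty(\mathbb R^2)$, and let $\varphi:\mathbb R\to\mathbb R$ be smooth and bounded. Then
$$\operatorname{Av}\int\zeta\chi\,\big(\varphi'(u)\,d\Delta f+\varphi''(u)|\nabla u|^2dy\big)\le\frac{\|\varphi\|_\infty}{\sqrt m}\Big\|\frac{\Delta(\zeta\chi)}w\Big\|_\infty.$$

*Proof.* The measure $\Delta\psi$ is carried by the walls, where $\chi=0$. So, after two integrations by parts, the integral on a fiber equals $\int\varphi(u)\Delta(\zeta\chi)\,dy$.

Put $g=\Delta(\zeta\chi)/w$. The average equals $m^{-1}\int\varphi(u)\sum_ig(x_i)\,d\rho$. The variables $g(x_i)$ are independent and have mean zero. Apply the Cauchy–Schwarz inequality. ∎

### 4.2 Rigidity of the hexagonal function

Every segment of length $2\delta$ meets the walls, and none is contained in them. By compactness and periodicity, there is an absolute $h_0\in(0,1/10)$ such that every such segment has a point at distance at least $2h$ from the walls, where $h=h_0\delta$. Put
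$$Z=\{y:\operatorname{dist}(y,\text{walls})\ge h\},\qquad W=\{y:\operatorname{dist}(y,\text{walls})\le h/2\}.$$
Every segment of length at least $2\delta$ then has a fixed positive fraction of its length in each of $Z$ and $W$.

Let $Sg(y)$ be the mean of $g$ over the disc $B(y,h)$, minus $g(y)$. By scaling and compactness, there is an absolute $\kappa>0$ such that
$$S\psi=0\ \text{ on }Z,\qquad S\psi\ge3\kappa\delta^2\ \text{ on }W.\tag{4}$$

**Lemma 10.** Let $0<\theta<1/10$ and $\delta\le\theta R$. Let $B_r$ denote discs with a common, arbitrary center. Suppose $f$ is convex and piecewise affine, and

1. $|B_{5R}\cap\{|f-\psi|>\theta^2R^2\}|\le\theta^2R^2$;
2. $\int_{B_{5R}\cap\{|f-\psi|\le R^2\}}\chi\,d\Delta f\le\theta^9R^2$.

Then $|B_R\cap\{|S(f-\psi)|>\kappa\delta^2\}|\le C\theta R^2$.

*Proof.* **Step 1: coarse bounds.** Let $y\in B_{4R}$. By hypothesis 1, there is $z$ with $|z|\le\theta R$ such that $|f-Q|\le2\theta^2R^2$ at each of $y-z$, $y+z$ and $y+2z$. Indeed, the excluded $z$ have area at most $\frac94\theta^2R^2<\pi\theta^2R^2$.

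Second differences of $f-Q$ with step $z$ are at least $-|z|^2$. Using those centered at $y$ and at $y+z$, we get $|f-Q|(y)\le7\theta^2R^2$. In particular, $|f-\psi|\le R^2$ on $B_{4R}$.

Comparing values at distance $\theta R$ gives
$$|a-y|\le C\theta R\quad\text{for every subgradient $a$ of $f$ at }y\in B_{3R}.\tag{5}$$
The divergence theorem now gives $\Delta f(B_{3R})\le CR^2$.

**Step 2: $f$ is nearly affine on the hexagons.** For $v\in\Lambda\cap B_{5R/2}$, let $\ell_v$ be a supporting affine function of $f$ at $v$, with slope $a_v$. Put $e_v=\max_{H_v}(f-\ell_v)$. We claim that
$$e_v\le C\theta\,\Delta f(B(v,4\delta))+C\theta^{-8}\int_{H_v}\chi\,d\Delta f.\tag{6}$$

Rescale so that $\delta=1$ and $v=0$. Put $g=f-\ell_0\ge0$ and $A=\Delta g(B(0,4))$. On the circle of radius $4$, convexity gives $\partial_rg\ge g/4$, so the mean of $g$ there is at most $A/(2\pi)$. By subharmonicity, $g\le CA$ on $B(0,2)$. Hence $g$ is $CA$-Lipschitz on $B(0,1)$.

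Let $g_\theta$ be a mollification of $g$ at radius $\theta/4$. On $(1-\theta)H_0$ we have $|g_\theta-g|\le C\theta A$ and
$$\|\nabla^2g_\theta\|\le\Delta g_\theta\le C\theta^{-8}\int_{H_0}\chi\,d\Delta g.$$
For $y\in H_0$, we have $g(y)\le g(y)+g(-y)-2g(0)$. On the right, replace $g$ by $g_\theta$ and $y$ by $(1-\theta)y$, at a cost of $C\theta A$. This proves (6).

Summing (6), and using Step 1 and hypothesis 2, gives
$$\sum_ve_v\le C\theta R^2.\tag{7}$$

**Step 3: the slopes are nearly holomorphic.** If $v,v'$ are neighbors, then $|\ell_v-\ell_{v'}|\le e_v+e_{v'}$ on their common wall. That wall is orthogonal to $v-v'$. So the component of $a_v-a_{v'}$ orthogonal to $v-v'$ has size at most $C(e_v+e_{v'})/\delta$.

Define $b(v)=a_v-v$, and extend $b$ affinely to each lattice triangle $T$. Let $e_T$ be the sum of $e_v$ over the vertices of $T$. The quadratic form $z\mapsto\langle Db|_T\,z,z^\perp\rangle$ has size at most $Ce_T/\delta^2$ on the unit vectors along the three sides of $T$. Three such values determine a quadratic form in the plane, and this form vanishes identically only for scalar matrices. Thus $Db|_T$ is within $Ce_T/\delta^2$ of a scalar matrix. In complex notation,
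$$|\bar\partial b|\le Ce_T/\delta^2\quad\text{on }T.$$

Take a cutoff $\xi$ equal to $1$ on $B_{3R/2}$ and supported in $B_{2R}$, with $|\nabla\xi|\le C/R$. By (5) and (7), $\|\bar\partial(\xi b)\|_1\le C\theta R^2$.

Let $s>0$. By (F6) and (7), all triangles in $B_{3R/2}$, except for a family of total area $C\theta R^2/s$, satisfy
$$\|Db|_T\|\le s,\qquad e_T\le s\delta^2.\tag{8}$$

**Step 4: conclusion.** Suppose the six triangles at $v$ satisfy (8). Let $v'$ be $v$ or one of its neighbors. On $H_{v'}$, the function $f-\psi$ is within $s\delta^2$ of an affine function with slope $b(v')$. This affine function agrees with the one for $v$ to within $2s\delta^2$ on the common wall, and $|b(v')-b(v)|\le s\delta$.

Hence $f-\psi$ is within $Cs\delta^2$ of a single affine function on all seven hexagons. So $|S(f-\psi)|\le Cs\delta^2$ on $H_v$. Choose $s=\kappa/C$. ∎

### 4.3 Reproducing the creases forces small cells

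Let $S_i$ denote $S$ acting in block $i$, and put
$$A_i=\{x\in\mathbb R^d:|S_iu(x)|>\kappa\delta^2\}.$$

**Lemma 11.** There is an absolute $\kappa_1>0$ with the following property. Let $G$ be a convex set of positive measure on which $F$ is affine. Put $\nu=\rho(\cdot\mid G)$, and let $k$ be the number of blocks $i$ with $\nu(A_i)\le\kappa_1$.

(a) We have $\rho(G)\le C^d\delta^{2k}$.

(b) If $R\ge\delta$ and $\nu(|u|>R^2)\le1/10$, then $\rho(G)\le C^d\delta^{2k}R^{d-2k}$.

*Proof.* A planar convex set of area at least $16\delta^2$ has diameter at least $4\delta$. The chords parallel to a diameter and at least half as long carry at least a quarter of its area. So the set has a fixed fraction of its area in each of $Z$ and $W$. Applying this to superlevel sets, we get an absolute $c_1\in(0,1)$ such that every integrable log-concave $p$ on $\mathbb R^2$ satisfies
$$\min\Big\{\int_Zp,\int_Wp\Big\}\ge c_1\Big(\int p-16\delta^2\|p\|_\infty\Big).\tag{9}$$

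Put $\kappa_1=c_1^2/4$, and suppose $\nu(A_i)\le\kappa_1$. Since $F$ is convex everywhere and affine on $G$, the function $S_iF$ is convex on $G$. So
$$G'=G\cap\{S_iF\le\kappa\delta^2\}$$
is convex. Let $p$ and $p'\le p$ be the densities of the $x_i$-marginals of $\nu$ and of its restriction to $G'$. Both are log-concave.

Let $x\in G\setminus A_i$. By (4), $x_i\in Z$ implies $x\in G'$, and $x_i\in W$ implies $x\notin G'$. With $\sigma=16\delta^2\|p\|_\infty$, two applications of (9) give
$$\kappa_1\ge\int_Wp'\ge c_1\Big(\int p'-\sigma\Big)\ge c_1\big(c_1(1-\sigma)-\kappa_1-\sigma\big).$$
Hence $\sigma\ge c_1/4$. By (F3), the entropy of $x_i$ under $\nu$ is at most $2\log\delta+C$.

Since $\rho$ is a product measure, relative entropy is superadditive over its factors:
$$\log\frac1{\rho(G)}=D(\nu\|\rho)\ge\sum_i D(\nu_i\|\rho_i).$$
Here $\nu_i,\rho_i$ are the marginals, including that of $x_*$ if present. Each term is nonnegative. Each is also at least $-\operatorname{Ent}(\nu_i)-C$, because $\rho_i$ has bounded density. This proves (a).

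For (b), it suffices to show that each scalar coordinate has entropy at most $\log R+C$ under $\nu$. Let $t_-<t_+$ be its $1/3$- and $2/3$-quantiles, and put $U=G\cap\{|u|\le R^2\}$. Let $U_-$ and $U_+$ be the parts of $U$ where the coordinate is at most $t_-$ and at least $t_+$, respectively. Both have measure greater than $1/10$. By (F1), so does $(U_-+U_+)/2$, which therefore meets $U$.

We obtain $x\in U_-$ and $x'\in U_+$ whose midpoint lies in $U$. Since $F$ is affine on $G$,
$$2R^2\ge\frac{\Phi(x)+\Phi(x')}2-\Phi\Big(\frac{x+x'}2\Big)\ge\frac{(t_+-t_-)^2}8-\delta^2.$$
Thus $t_+-t_-\le CR$. The density of the coordinate has maximum at least $c/R$, and (F3) finishes the proof. ∎

## 5. Proof of Theorem 2

Take $\delta=n^{-1/4}\log n$ and $K_n=K_\delta$. Then $\delta\to0$ and $\delta^2\sqrt n\to\infty$. Fix $\varepsilon<1$, and consider polytopes with $N=N(n)$ facets and relative error at most $\varepsilon$.

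By Lemma 7, there are $\alpha>0$ and $M_0\ge1$, depending only on $\varepsilon$, such that $\rho(\Omega\cap\{|u|\le M_0\})\ge3\alpha$ for large $n$. Apply Lemma 8 with $M=M_0$ and a large fixed $k$, and delete the steep pieces. We may then assume that
$$\rho(|u|\le M_0)\ge2\alpha,\qquad|\nabla F|\le C(\varepsilon)\sqrt n.\tag{10}$$

**Claim.** For every fixed $M$,
$$\frac1m\sum_i\rho\big(A_i\cap\{|u|\le M\}\big)\to0.$$

*Proof.* Fix $R\ge1$ and $0<\theta<1/10$, and put $M'=M+R^2+2$. Discs are centered at $0$. Let $0\le\zeta\le1$ be a smooth cutoff equal to $1$ on $B_{5R}$ and supported in $B_{6R}$. By (10),
$$\operatorname{Av}\int_{B_{6R}}|\nabla u|^2\,dy\le C(R,\varepsilon).\tag{11}$$

For $\eta>0$, choose a bounded smooth nondecreasing $\varphi$ with $\varphi',\varphi''\ge1$ on $[-M',M']$ and $\varphi''\ge-\eta$ everywhere. For this, take $\varphi'$ to be a compactly supported bump that descends slowly. The right side in Lemma 9 is $O(1/(\delta^2\sqrt n))=o(1)$. Using (11) and letting $\eta\to0$, we obtain
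$$\operatorname{Av}\int_{B_{5R}\cap\{|u|\le M'\}}\chi\,\big(d\Delta f+|\nabla u|^2dy\big)\to0.\tag{12}$$

Let $\bar u$ be $u$ truncated to $[-M',M']$. The area of $B_{5R}\cap\{\chi<s\}$ tends to $0$ with $s$, uniformly in $\delta$. Apply Cauchy–Schwarz, using (11) on this set and (12) on its complement. This gives $\operatorname{Av}\int_{B_{5R}}|\nabla\bar u|\to0$.

Let $\gamma$ be the mean of $\bar u$ on $B_{5R}$; it depends on the fiber. By the Poincaré inequality and (12), all but a proportion $o(1)$ of the fibers satisfy
$$\int_{B_{5R}}|\bar u-\gamma|\le\theta^4,\qquad\int_{B_{5R}\cap\{|u|\le M'\}}\chi\,d\Delta f\le\theta^9.$$
Consider such a fiber. If $|\gamma|>M+1$, then $B_R\cap\{|u|\le M\}$ has area at most $\theta^4$. Otherwise $f-\gamma$ satisfies both hypotheses of Lemma 10.

The upper limit of the quantity in the claim is therefore at most $C\theta R^2+Ce^{-cR^2}$. Let $\theta\to0$ and then $R\to\infty$. ∎

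For each cell of $F$, let $G$ be its intersection with $\{u\ge-M_0\}$. Since $u$ is concave on the cell, $G$ is convex. Put $\nu=\rho(\cdot\mid G)$, and keep only those $G$ for which $\nu(u\le M_0)\ge\alpha$. By (10), their total $\rho$-measure is at least $\alpha$.

For such $G$, the function $s\mapsto\nu(u\ge s)$ is log-concave by (F1). It equals $1$ at $-M_0$ and is at most $1-\alpha$ at $2M_0$. Hence there is a fixed $M=M(\varepsilon)$ such that $\nu(|u|>M)\le\kappa_1/2$.

Apply the claim with this $M$. By Markov's inequality, a subfamily of these sets $G$, of total measure at least $\alpha/2$, has $\nu(A_i)\le\kappa_1$ for all but $o(m)$ blocks, uniformly in $G$. By Lemma 11(a), each such $G$ has measure at most $C^d\delta^{(1-o(1))d}$. Therefore
$$N\ge\frac\alpha2\,C^{-d}\,\delta^{-(1-o(1))d}=n^{(1/4-o(1))n}.$$
The matching upper bound on $N_n(\varepsilon)$ follows from Theorem 1. ∎

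## 6. Proof of Theorem 3

Put
$$\theta=\frac1{\log n},\qquad\delta=\min\{n^{-1/4},\,c_0N^{-1/d}\},\qquad R^2=\theta^{12}\sqrt n\,\delta^2,$$
where $c_0$ is a small absolute constant. Then $R\le\theta^6$. Also $\delta/R=\theta^{-6}n^{-1/4}$ is smaller than any fixed power of $\theta$ when $n$ is large.

Suppose a polytope with at most $N$ facets approximates $K_\delta$ with relative error at most $\theta^{15}R^2=\theta^{27}\sqrt n\,\delta^2$. We derive a contradiction, which proves the theorem.

By Lemma 7, followed by Lemma 8 with $M=k=1$, we may assume that
$$\rho(|u|>\theta^2R^2)\le C\theta^{13},\qquad|\nabla F|\le C\sqrt n.\tag{13}$$

Let $r=(3\beta^{-1}\log(1/\theta))^{1/2}$. For large $n$, we have $w\ge\theta^2$ on $B(0,r+2)$, $\rho(|x_i|>r-1)\le\theta$, and $r\le1/\theta$. Let $0\le\zeta\le1$ be a smooth cutoff equal to $1$ on $B(0,r+1)$ and supported in $B(0,r+2)$, with first and second derivatives bounded by $C$.

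**Step 1: there is little curvature off the walls.** Choose a smooth nondecreasing $\varphi$ with
$$|\varphi|\le2R^2,\qquad\varphi'=1\text{ on }[-R^2,R^2],\qquad\varphi''\ge-CR^{-2}1_{[R^2,2R^2]}.$$
Lemma 9 gives
$$\operatorname{Av}\int_{\{|u|\le R^2\}}\zeta\chi\,d\Delta f\le C\theta^{10}+\frac C{R^2}\operatorname{Av}\int_{\{R^2\le u\le2R^2\}}\zeta|\nabla u|^2\,dy.\tag{14}$$

To bound the last term, put $\tilde u=f-Q$ on each fiber. Then $u-\delta^2\le\tilde u\le u$, $|\nabla u-\nabla\tilde u|\le\delta$ and $\Delta\tilde u\ge-2$. Let $g(s)=\min\{(s-R^2/2)_+,2R^2\}$. Testing $\Delta\tilde u\ge-2$ against $\zeta g(\tilde u)$ gives
$$\int\zeta g'(\tilde u)|\nabla\tilde u|^2\le\int g(\tilde u)\big(2\zeta+|\nabla\zeta||\nabla\tilde u|\big)\le CR^2\int_{B(0,r+2)\cap\{u>R^2/2\}}(r+|\nabla f|)\,dy.$$

By (13), $m^{-1}\sum_i|\nabla_{x_i}F|\le C$ almost everywhere. So the average of the right side is at most $CR^2\theta^{-2}\theta^{13}r\le CR^2\theta^{10}$. Also $g'(\tilde u)=1$ wherever $R^2\le u\le2R^2$, and $r^2\delta^2/R^2\le\theta^{10}$. Thus (14) yields
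$$\operatorname{Av}\int_{B(0,r+1)\cap\{|u|\le R^2\}}\chi\,d\Delta f\le C\theta^{10}.\tag{15}$$

**Step 2: the creases are reproduced.** By (13),
$$\operatorname{Av}\big|B(0,r+1)\cap\{|u|>\theta^2R^2\}\big|\le C\theta^{11}.$$
Combine this with (15), Fubini's theorem and Markov's inequality. The set of centers $z\in B(0,r)$ at which a hypothesis of Lemma 10 fails has average area at most $C\theta$.

On a fiber, let $E=\{y:|Su(y)|>\kappa\delta^2\}$. Since $rR\le1$, the density $w$ varies by a bounded factor on each disc $B(y,R)$ with $|y|\le r$. Hence
$$\int_{E\cap B(0,r-1)}w\le\frac C{R^2}\int_{B(0,r)}|E\cap B(z,R)|\,w(z)\,dz.$$
Use Lemma 10 at the centers where it applies, and the trivial bound at the others. Adding the contribution of $|x_i|>r-1$, we get
$$\frac1m\sum_i\rho(A_i)\le C\theta.\tag{16}$$

**Step 3: counting cells.** By (13), (16) and Markov's inequality, there are cells $G$ of total measure at least $1/2$ whose conditional measures $\nu$ satisfy
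$$\nu(|u|>R^2)\le\frac1{10},\qquad\frac1m\sum_i\nu(A_i)\le C\theta.$$
For each of them, all but $C\theta m$ blocks satisfy $\nu(A_i)\le\kappa_1$. Since $R/\delta\le n^{1/4}$ and $\theta=1/\log n$, Lemma 11(b) gives
$$\rho(G)\le(C\delta)^d\,n^{(C\theta d+1)/4}\le(C_3\delta)^d,$$
where $C_3$ does not depend on $c_0$. There are at most $N$ cells, so
$$\tfrac12\le N(C_3\delta)^d\le(C_3c_0)^d.$$
This is false for $c_0=1/(4C_3)$. ∎
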